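\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rema}[theo]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Exp}{Exp}

\title{Vectors of Higher Rank That No Change\\ of Nonpositively Curved Metric Removes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section*{Abstract}
Let $M$ be a closed manifold of nonpositive curvature and $\cR_>$ its set of unit vectors of higher rank. If $\pi_1(M)$ is not Gromov hyperbolic, then every nonpositively curved metric on $M$ has flats, so $\cR_>$ is never empty. We show that a hyperbolic fundamental group can force vectors of higher rank as well.

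In every sufficiently large dimension we construct a closed nonpositively curved manifold without flats on which \emph{every} metric of nonpositive curvature has a closed geodesic of higher rank. The same holds for all closed manifolds with commensurable fundamental group. None of these metrics has an Anosov geodesic flow, and none is real analytic.

\section{Preliminaries}

\subsection{Introduction}

Let $M$ be a closed Riemannian manifold with sectional curvature $K\le0$ and universal covering $X$. A unit vector has \emph{higher rank} if its geodesic carries a nonzero parallel Jacobi field orthogonal to the geodesic. As in Reinold's thesis \cite{Rei}, the set of these vectors is called $\cR_>$.

\paragraph{Between Negative and Nonpositive Curvature.}
There are two implications
\[
K<0\quad\Longrightarrow\quad \cR_>=\emptyset\quad\Longrightarrow\quad X\text{ contains no flat plane.}
\]
By a theorem of Eberlein \cite{Eb73}, the second condition says that the geodesic flow is Anosov. The third is equivalent to the visibility axiom of Eberlein and O'Neill \cite{EO,Eb72}, and to Gromov hyperbolicity of $\pi_1(M)$. So it does not depend on the metric.

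For a fixed metric neither implication can be reversed. It is an old question, usually attributed to Eberlein, whether they can be reversed after a change of the metric. In dimensions two and three they can, by uniformization and geometrization. In dimension four, Davis, Januszkiewicz and Lafont \cite{DJL} separate Riemannian from singular nonpositive curvature, but their obstruction is a flat, and it says nothing about hyperbolic groups.

\paragraph{Objective.}
Building on work of Buyalo and Schroeder \cite{BS}, Reinold proves that $\cR_>$ can be \emph{avoided} when it is small. If its base points lie in a stratified set of dimension less than $\frac12\dim M$, then every point lies on a geodesic which keeps a uniform distance from $\cR_>$. We ask whether $\cR_>$ can be \emph{removed} when it is small and there are no flats. The answer is no, so already the second implication cannot be reversed.

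\paragraph{Main Theorem.} The proof is completed in Section~\ref{s:close}.

\begin{theo}\label{main}
There is an integer $d$ such that for every $n\ge d+2$ there is a closed connected smooth Riemannian $n$-manifold $M$ with $K\le 0$ and the following properties.
\begin{enumerate}
\item All planes of zero curvature are tangent to a compact totally geodesic submanifold with boundary, of dimension $d$.
\item The universal covering contains no flat plane, so $\pi_1(M)$ is hyperbolic.
\item Let $M'$ be a closed Riemannian manifold of any dimension with $K\le0$. Suppose that a subgroup of finite index in $\pi_1(M)$ embeds in $\pi_1(M')$. Then $M'$ has a closed geodesic of higher rank, and its universal covering contains a flat totally geodesic triangle.
\end{enumerate}
\end{theo}

For $n>2d$ the first property puts $M$ within the scope of Reinold's theorem.

\begin{coro}\label{cor}
Let $M'$ be a closed manifold homotopy equivalent to a finite covering of $M$. No nonpositively curved metric on $M'$ has an Anosov geodesic flow, and none is real analytic. In particular $M'$ has no metric of negative curvature.
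\end{coro}

\paragraph{Sources of the Method.}
The inequality behind the third property is Garland's method \cite{Gar,Zuk}, in the form for harmonic maps due to Wang \cite{Wan} and to Izeki and Nayatani \cite{IN}. There a large spectral gap in the links of a complex forces a fixed point. We build a hyperbolic complex whose gap is exactly critical, and whose extremal functions are all odd. The conclusion comes from the case of equality, as in the geometric superrigidity of Mok, Siu and Yeung \cite{MSY}.

To put the complex into a manifold we use a conformal change near a $2$-convex boundary. The idea of trading $2$-convexity for convexity goes back to Gromov \cite{Gro}; see Wang and Zhu \cite{WZ} for recent extension theorems in negative curvature. The manifold is closed up by Ontaneda's Riemannian hyperbolization \cite{Ont}.

\subsection{Structure of the Text}

\paragraph{Section~\ref{s:conf}:} We construct a finite configuration of points and lines which has no short cycles and a critical spectral gap.
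\paragraph{Section~\ref{s:complex}:} The configuration becomes the link of a finite $2$-complex $Y$ with hyperbolic fundamental group. We develop $Y$ into a symmetric space of rank two.
\paragraph{Section~\ref{s:force}:} The group $\pi_1(Y)$ forces a closed geodesic of higher rank.
\paragraph{Section~\ref{s:thick}:} We thicken $Y$ to a complete manifold with $K\le0$.
\paragraph{Section~\ref{s:close}:} We raise the dimension and close the manifold up.

\subsection{Notation}

For a point $x$ of a Hadamard manifold, $\log_x$ is the inverse of $\exp_x$. Flat triangles are understood to be nondegenerate. Means, scalar products and norms of functions on a finite set refer to the uniform probability measure. We put $\ZZ_3=\ZZ/3\ZZ$ and $\omega=e^{2\pi\sqrt{-1}/3}$.

\subsection{Results Used Without Proof}

We use the basic theory of CAT(0) spaces from \cite{BH}, including the link condition and the flat plane theorem. We also need the following four results.

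\begin{theo}[Triangle comparison, {\cite[II.1.7, II.2.9]{BH}}]\label{comp}
In a Hadamard manifold, $d(y,z)\ge|\log_xy-\log_xz|$. If equality holds, then $x,y,z$ lie on a geodesic or span a flat totally geodesic triangle.
\end{theo}

\begin{theo}[{\cite[Theorem 1.3]{Tro}}, applied to Hermitian dilations]\label{hoeff}
Let $Z_1,\dots,Z_s$ be independent random $q\times q$ matrices of mean zero and operator norm at most $2$. Then $\|\frac1s\sum Z_t\|\ge\epsilon$ has probability at most $2q\,e^{-s\epsilon^2/32}$.
\end{theo}

\begin{theo}[Bartels and L\"uck \cite{BL}]\label{wh}
A torsion free group acting properly and cocompactly by isometries on a finite dimensional CAT(0) space has trivial Whitehead group.
\end{theo}

\begin{theo}[Ontaneda {\cite[Section 11 of the arXiv version]{Ont}}]\label{cap}
Let $(B,h)$ be a closed connected Riemannian manifold which bounds a compact smooth manifold and satisfies $\operatorname{Wh}(\pi_1B)=0$. For arbitrarily large $T$ there is a compact connected Riemannian manifold $W$ with $K<0$ and nonempty boundary, such that each boundary component has a collar isometric to
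\[
\big([T,T+1]\times B,\ dt^2+e^{2t}h\big),
\]
with the boundary at $t=T$.
\end{theo}

The manifold $W$ is the compact part of the manifold built in the proof of Theorem~A of \cite{Ont}; see also Theorem~1.1 of \cite{Bel} and the discussion around it. Those theorems are phrased for a cusp attached along $t=T$. The construction of $W$, by hyperbolizing a manifold with a cone point of link $B$, does not involve the cusp.

\section{A Critical Configuration}\label{s:conf}

Let $\Sigma\subset\RR^\nu$ be a finite set of vectors of the same positive length, and let $\cL$ be a set of triples $\ell=(u_0,u_1,u_2)\in\Sigma^3$ with $u_0+u_1+u_2=0$. We call the elements of $\ZZ_3\times\Sigma$ \emph{points} and those of $\cL$ \emph{lines}. The line $\ell$ passes through the three points $(k,u_k)$. For a function $f$ on the points, $\bar f(\ell)$ is the mean of $f$ over the points of $\ell$.

\begin{defi}
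The configuration is \emph{critical} if $\Sigma=-\Sigma$, $\cL=-\cL$, and:
\begin{enumerate}
\item[(C1)] Every point lies on the same number $D\ge3$ of lines.
\item[(C2)] The incidence graph of points and lines has no cycle of length less than $10$.
\item[(C3)] If $f$ has mean zero, then $\|\bar f\|^2\le\frac12\|f\|^2$. Equality implies that $f$ is odd, that is, $f(k,-u)=-f(k,u)$.
\end{enumerate}
\end{defi}

By taking coordinates, (C3) extends to functions with values in a Euclidean space.

\begin{prop}\label{conf}
For every large $m$ there is a critical configuration in $\RR^{4m}$.
\end{prop}

We first compute the spectrum of a very symmetric configuration, and then thin it out at random.

\subsection{The Full Configuration}

Let $H$ be the binary tetrahedral group. It consists of the $24$ unit quaternions $\pm1,\pm\mathbf i,\pm\mathbf j,\pm\mathbf k$ and $\frac12(\pm1\pm\mathbf i\pm\mathbf j\pm\mathbf k)$. Put
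\[
H'=H\cdot(1+\mathbf i),\qquad C=\{\tfrac12(-1\pm\mathbf i\pm\mathbf j\pm\mathbf k)\}.
\]
Then $H'$ is the set of Hurwitz integers of length $\sqrt2$, and $C$ is the set of elements of order three in $H$. The group $H$ acts simply transitively on $H$ and on $H'$ by left multiplication.

The triples in $H$ with sum zero are the $(h,hc,hc^2)$ with $c\in C$. They form $8$ orbits. If one prescribed entry of a triple with sum zero is in $H'$ and the other two are in $H$, then these two are orthogonal. Such triples form $6$ orbits.

Let $\Sigma$ be the set of vectors of $m$ quaternions with one coordinate in $H'$ and all others in $H$. The position of the exceptional coordinate is the \emph{type} of the vector. The group $H^m$ acts simply transitively on the vectors of each type. A triple in $\Sigma^3$ is \emph{admissible} if its sum is zero and its three types are distinct. Define a symmetric operator $P$ on $L^2(\Sigma)$ by letting $\langle f,Pf'\rangle$ be the mean of $f(u_0)f'(u_1)$ over all admissible triples. Any other pair of entries gives the same operator.

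Split $L^2(H)=E_0\oplus\dots\oplus E_4$ into real isotypic components. Here $E_0$ consists of the constants and $E_1$ of the linear functions. The space $E_2$ belongs to the representation of dimension three, $E_3$ to the two remaining representations of dimension two, and $E_4$ to the two nontrivial characters. The functions in $E_1$ and $E_3$ are odd, and the others are even.

The mean of $f(hc)$ over $c\in C$ acts on each $E_i$ as a scalar $\alpha$. The mean of $f(hq)$ over $q\in\{\pm\mathbf i,\pm\mathbf j,\pm\mathbf k\}$ acts as a scalar $\kappa$. Both are read from the character table of $H$.

Let $Q:L^2(H)\to L^2(H')$ take the mean over the six $h$ with $\langle h,h'\rangle=-1$. These six form an octahedron, so one of them makes the angle $\pi/3$ with four of the others and the angle $\pi/2$ with the last. Hence $Q^*Q$ acts as $\beta^2=\frac16(1\pm4\alpha+\kappa)$, with the minus sign on odd functions. The values are
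\[
\begin{array}{c|ccccc}
&E_0&E_1&E_2&E_3&E_4\\\hline
\alpha&1&-1/2&0&1/4&-1/2\\
\kappa&1&0&-1/3&0&1\\
\beta&1&1/\sqrt2&1/3&0&0
\end{array}
\]

Identify $L^2(H')$ with $L^2(H)$ by an equivariant isometry which turns $Q$ into $\sqrt{Q^*Q}$. Then $L^2(\Sigma)$ is the orthogonal sum of the spaces
\[
L_\pi=\RR^m\otimes E_{\pi(1)}\otimes\dots\otimes E_{\pi(m)},\qquad \pi\in\{0,\dots,4\}^m,
\]
where $\RR^m$ records the type. Write $\alpha_x,\kappa_x,\beta_x$ for the scalars of $E_{\pi(x)}$. Once the three types $a,b,c$ of an admissible triple are given, its coordinates are independent. So $P$ acts on $L_\pi$ as $A\otimes\mathrm{id}$, where $A_{aa}=0$ and
\begin{equation}\label{matrix}
A_{ab}=\frac{\beta_a\beta_b}{(m-1)(m-2)}\sum_{c\ne a,b}\kappa_c\prod_{x\ne a,b,c}\alpha_x\qquad(a\ne b).
\end{equation}
The \emph{weight} of $\pi$ is the number of its nonzero entries.

\begin{lemm}\label{spec}
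Let $m$ be large.
\begin{enumerate}
\item In weight at least two, $\|P\|\le\frac14-\frac1{5m^2}$.
\item In weight at most one, the eigenvalues of $P$ on the complement of the constants lie in $[-\frac12,\frac14)$. The eigenfunctions for $-\frac12$ are odd.
\end{enumerate}
\end{lemm}

\begin{proof}
1. All entries of $A$ are at most $1/(m-1)$ in absolute value. So deleting three rows and columns changes the norm by $O(m^{-1/2})$. In weight at least three, delete those of three indices with $\pi(x)\ne0$. The remaining entries are at most $(\frac18+\frac3{m-2})/(m-1)$ in absolute value. Thus $\|A\|\le\frac18+O(m^{-1/2})$, uniformly in $\pi$.

In weight two, with nonzero entries at $x$ and $y$, the same argument gives $\|A\|\le|\alpha_x\alpha_y|+O(m^{-1/2})$. This leaves the cases $\pi(x),\pi(y)\in\{1,4\}$. By \eqref{matrix}, for $m\ge8$ each $|A_{ab}|$ is largest when $\pi(x)=\pi(y)=1$. In that case the matrix $(|A_{ab}|)$ has a Perron vector which is constant on $\{x,y\}$ and on its complement. So its norm is the larger eigenvalue of a symmetric $2\times2$ matrix $S$, where
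\[
S_{11}=\frac1{2(m-1)},\qquad S_{22}=\frac{(m-3)(m-4)}{4(m-1)(m-2)},\qquad S_{12}^2=\frac{(m-3)^2}{4(m-1)^2(m-2)}.
\]
The matrix $\frac14-S$ has trace in $(0,\frac12)$ and determinant
\[
\frac{(m-3)(4m-10)-4(m-3)^2}{16(m-1)^2(m-2)}=\frac{m-3}{8(m-1)^2(m-2)}.
\]
Its smaller eigenvalue is at least twice the determinant, hence at least $1/(5m^2)$.

2. In weight zero the eigenvalues are $1$, on the constants, and $-1/(m-1)$. In weight one let $\pi(x)\ne0$. On vectors which vanish at $x$ and have sum zero, $A$ is a scalar of size $O(1/m)$. On their orthogonal complement it is
\[
\begin{pmatrix}0&\beta_x/\sqrt{m-1}\\ \beta_x/\sqrt{m-1}&((m-3)\alpha_x+\kappa_x)/(m-1)\end{pmatrix}.
\]
For $E_1$ the eigenvalues are $-\frac12$ and $\frac1{m-1}$, and $L_\pi$ consists of odd functions. For $E_2$ they tend to zero. For $E_3$ they are $0$ and $\frac{m-3}{4(m-1)}$. For $E_4$ they are $0$ and $-\frac{m-5}{2(m-1)}$.
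\end{proof}

The exceptional coordinate is needed only for the strict inequality in weight two. Without it, products of two linear functions would be even extremal functions in (C3).

\subsection{Construction}

Fix an ordered triple of distinct types. In each coordinate there are $8$ or $6$ possible orbits of quaternion triples. Independently for each coordinate, choose a uniformly random list of length $24$ in which these orbits occur equally often. For $1\le j\le24$, the $j$-th entries of the $m$ lists define an $H^m$-orbit of admissible triples.

Doing this for every ordered triple of distinct types gives a \emph{batch}. Take $m^8$ independent batches. We have now \emph{selected} at most $24m^{11}$ orbits. Let $\cL$ be their union, for the moment counted with multiplicity.

A selected orbit with types $(a_0,a_1,a_2)$ has exactly one line through each point $(k,u)$ with $u$ of type $a_k$. This gives (C1). Since $-1\in H^m$, we also have $\cL=-\cL$.

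\subsection{Properties of the Construction}

\begin{proof}[Proof of Proposition~\ref{conf}]
We show that (C2) and (C3) each hold with probability tending to one as $m\to\infty$.

\emph{Condition (C2).} Consider a cycle with $j\in\{2,3,4\}$ lines, belonging to the selected orbits $\lambda_1,\dots,\lambda_j$. Consecutive orbits are distinct, because an orbit has at most one line through a point. Along the $i$-th line the index $k\in\ZZ_3$ changes by $e_i=\pm1$, and $\sum e_i\equiv0\pmod 3$. There are at least $m-12$ coordinates $x$ which are not a type of any $\lambda_i$. In such a coordinate $\lambda_i$ has the form $(h,hc,hc^2)$ with $c=c_x(\lambda_i)\in C$. Since the cycle closes up,
\begin{equation}\label{relation}
c_x(\lambda_1)^{e_1}\cdots c_x(\lambda_j)^{e_j}=1.
\end{equation}

There is an assignment of values in $C$ to the distinct $\lambda_i$ which violates \eqref{relation} and uses no value more than twice. If some orbit occurs only once, give the others distinct values and then choose its value suitably. Otherwise $j=4$, $\lambda_1=\lambda_3$, $\lambda_2=\lambda_4$ and $\sum e_i=0$. If $e_1=-e_3$, the product is a commutator, and we choose two values which do not commute. If $e_1=e_3$, we choose the values $c$ and $c^{-1}$, and the product is $c^{\pm4}\ne1$.

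This assignment has probability at least $24^{-4}$, independently in each of these coordinates. So given $\lambda_i$ and $e_i$ produce a cycle with probability at most $(1-24^{-4})^{m-12}$. There are $O(m^{44})$ choices for them, and (C2) follows. The case $j=2$ shows that no line is repeated.

\emph{Condition (C3).} Let $\langle f,T_kf'\rangle$ be the mean of $f(u_k)f'(u_{k+1})$ over $\cL$. The operators $T_k$ commute with $H^m$, so they preserve each $L_\pi$. The joint distribution of the types and of any one coordinate is the same on $\cL$ as on all admissible triples. Hence $T_k=P$ in weight at most one.

Moreover $T_k$ is the mean of $m^8$ independent doubly stochastic operators with expectation $P$, and $|\Sigma|=m\,24^m$. By Theorem~\ref{hoeff} we have $\|T_k-P\|\le m^{-3}$ for all $k$, with probability tending to one. Then $\|T_k\|<\frac14$ in weight at least two, by Lemma~\ref{spec}.

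Write $f_k=f(k,\cdot)$. Since $3\|f\|^2=\sum\|f_k\|^2$ and $9\|\bar f\|^2=\sum\|f_k\|^2+2\sum\langle f_k,T_kf_{k+1}\rangle$, the inequality in (C3) reads
\[
\sum_k\langle f_k,T_kf_{k+1}\rangle\le\frac14\sum_k\|f_k\|^2 .
\]
Both sides split over the part of weight at least two and the eigenspaces of $P$ in weight at most one. On the first part the inequality is strict for $f\ne0$. The same is true for constants $f_k$ with sum zero. On an eigenspace with eigenvalue $\lambda\in[-\frac12,\frac14)$ we use
\[
-\frac12\sum\|f_k\|^2\le\sum\langle f_k,f_{k+1}\rangle\le\sum\|f_k\|^2.
\]
This gives the inequality, and for $f\ne0$ equality requires $\lambda=-\frac12$. By Lemma~\ref{spec} such functions are odd.
\end{proof}

\section{A Complex of Flat Triangles}\label{s:complex}

Fix a critical configuration in $\RR^\nu$ and rescale $\Sigma$ to consist of unit vectors. Put $d=2\nu$.

\subsection{The Complex}

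The complex $Y$ has vertices $v_i$ and $w_j$ for $i,j\in\ZZ_3$, and $c_\ell$ for $\ell\in\cL$. For each $u\in\Sigma$ there is a \emph{long edge} $e(i,j,u)$ from $v_i$ to $w_j$. Each $c_\ell$ is joined to each of the six vertices $v_i,w_j$ by a \emph{short edge}. For each $\ell=(u_0,u_1,u_2)$ and all $i,j$ there is a triangle with vertices $v_i,w_j,c_\ell$ and long edge $e(i,j,u_{j-i})$.

The link of $c_\ell$ is the complete bipartite graph $K_{3,3}$. The links of $v_i$ and $w_j$ are the incidence graph: the edge $e(i,j,u)$ gives the point $(j-i,u)$, and the short edge to $c_\ell$ gives the line $\ell$.

Make each triangle Euclidean and isosceles, with a right angle at $c_\ell$ and hypotenuse $1$. Let $\tilde Y$ be the universal covering and $G=\pi_1(Y)$.

\begin{lemm}\label{group}
The space $\tilde Y$ is a Gromov hyperbolic CAT(0) simplicial complex. No subgroup of finite index in $G$ is free.
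\end{lemm}

\begin{proof}
By (C2) the link condition holds, so $\tilde Y$ is CAT(0) and its closed cells are embedded and convex. Two of them meet in a convex union of faces, hence in one face. The link condition also holds for hyperbolic triangles with angles $\frac\pi2,\frac\pi5,\frac\pi5$, so $G$ is hyperbolic. Finally $\chi(Y)=6-9|\Sigma|+4D|\Sigma|>1$. Every finite covering of $Y$ is thus aspherical with Euler characteristic greater than one, and its fundamental group is not free.
\end{proof}

Write $\tilde Y_R$ for $\tilde Y$ with all distances multiplied by $R$.

\begin{lemm}\label{centre}
There are $\epsilon_0,C_0>0$, independent of $R$, with the following property. If $y\in\tilde Y_R$ and $s\le\epsilon_0R$, then the closed triangles meeting the closed ball of radius $s$ about $y$ have a common vertex, and a common point $y_*$ with $d(y,y_*)\le C_0s$.
\end{lemm}

\begin{proof}
The barycentric coordinates are $(L/R)$-Lipschitz for some $L$. Take $\epsilon_0<1/(3L)$. At least one coordinate of $y$ exceeds $Ls/R$. Each such coordinate is positive on the ball, so its vertex belongs to all the triangles in question. The face spanned by these vertices has distance $O(s)$ from $y$.
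\end{proof}

\subsection{Development into a Symmetric Space}

Let $X_0=SO_0(2,\nu)/(SO(2)\times SO(\nu))$, with base point $o$. This is a symmetric space of noncompact type, of rank two and dimension $d$. Its tangent space $\fp$ at $o$ is the space of real $2\times\nu$ matrices, which we identify with $\CC^\nu$ and give the standard norm. The factor $SO(2)$ acts by scalar multiplication. For $a\in\fp$ let $\Exp a$ be the corresponding transvection.

Let $z\cdot z'$ be the complex bilinear product. If $z\cdot z=0$, then the real and imaginary parts of $z$ are orthogonal, so $z$ and $\bar z$ commute in the Lie algebra. Applying this to unit multiples of $z$ and using the action of $SO(2)$, we see that $\lambda z$ and $\mu\bar z$ commute whenever $|\lambda|=|\mu|=1$.

\begin{prop}\label{dev}
There is $\Lambda\ge1$ with the following property. For every $R>0$ there are an isometric action of $G$ on $X_0$ and an equivariant map $\Phi:\tilde Y_R\to X_0$ such that:
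\begin{enumerate}
\item[(D1)] $\Phi$ maps each triangle isometrically into a flat. In particular it is $1$-Lipschitz.
\item[(D2)] If $d(y,y')\le\epsilon_0R$, then $d(y,y')\le\Lambda\,d(\Phi y,\Phi y')$.
\end{enumerate}
\end{prop}

\begin{proof}
For $\ell=(u_0,u_1,u_2)$ put $z=z_\ell=\frac13\sum\omega^{-k}u_k$. Then $u_k=\omega^kz+\omega^{-k}\bar z$, so $z$ determines $\ell$. Since $1=|u_k|^2=2|z|^2+2\operatorname{Re}(\omega^{2k}z\cdot z)$ for all $k$, we have $z\cdot z=0$ and $|z|^2=\frac12$. Define a $\fp$-valued cochain on $Y$ by
\[
\eta(v_i\to c_\ell)=\omega^iz_\ell,\qquad\eta(c_\ell\to w_j)=\omega^j\bar z_\ell,\qquad\eta(e(i,j,u))=\omega^{-i-j}u .
\]
It is closed, because $\omega^{-i-j}u_{j-i}=\omega^iz+\omega^j\bar z$. On each triangle its values commute and form the sides of a right isosceles triangle with hypotenuse $1$.

For a vertex $y$ of $\tilde Y$, let $\eta_y$ be the map from its closed star to $\fp$ which is affine on triangles, vanishes at $y$ and sends a neighbour $y'$ to $\eta(y\to y')$. We claim that $\eta_y$ is injective. Over $c_\ell$ this is clear, since $\CC z\perp\CC\bar z$. Over $v_i$ the nonzero values are positive multiples of the vectors
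\[
a=\omega^iz+t\omega^j\bar z,\qquad0\le t\le1 .
\]
The ratio $(a\cdot a)/|a|^2=\omega^{i+j}\,2t/(1+t^2)$ depends only on the ray of $a$. It determines $t$, hence $a$, and it determines $j$ if $t>0$. For $t<1$ we recover the line $\ell$ from
\[
a-t\omega^{i+j}\bar a=(1-t^2)\omega^iz .
\]
For $t=1$ we recover the long edge from $a=\omega^{-i-j}u$. This proves the claim over $v_i$, and the argument over $w_j$ is symmetric.

Since $\tilde Y$ is simply connected, there are isometries $I(y)$ of $X_0$, one for each vertex, with $I(y')=I(y)\Exp(R\,\eta(y\to y'))$ along every edge. For $\gamma\in G$ the isometry $I(\gamma y)I(y)^{-1}$ is independent of $y$, and this defines the action. On the star of $y$ put $\Phi=I(y)\circ\exp_o\circ(R\,\eta_y)$. These definitions agree on each triangle, because the values of $\eta$ there commute, and (D1) holds.

Two points as in (D2) lie in one closed star, by Lemma~\ref{centre}. An injective piecewise linear map of a finite connected complex has a Lipschitz inverse, there are finitely many maps $\eta_y$ up to $G$, and $\exp_o$ does not decrease distances. This gives (D2).
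\end{proof}

\section{Forcing Higher Rank Vectors}\label{s:force}

In this section we map $Y$ harmonically into an arbitrary closed manifold of nonpositive curvature. The critical gap turns every comparison inequality into an equality.

\begin{prop}\label{force}
Let $M'$ be a closed Riemannian manifold with $K\le0$ and universal covering $X'$. Suppose that a subgroup $G_0$ of finite index in $G$ embeds in $\pi_1(M')$. Then $X'$ contains a flat totally geodesic triangle, and $M'$ has a closed geodesic of higher rank.
\end{prop}

\begin{proof}
Put $Y_0=\tilde Y/G_0$ and consider equivariant maps $F$ from the vertices of $\tilde Y$ to $X'$. Every triangle has one vertex $v$, $w$, $c$ of each of the three kinds. Put
\[
p=d(Fv,Fc),\qquad q=d(Fw,Fc),\qquad h=d(Fv,Fw),
\]
and let $[\,\cdot\,]$ denote the mean over the triangles of $Y_0$.

Choose $F$ to minimize $[p^2+q^2]$. A minimizer exists: extend the maps geodesically over the edges and apply the Arzel\`a--Ascoli theorem to the resulting maps from the $1$-skeleton of $Y_0$ to $M'$, which lie in one homotopy class. Each short edge lies in three triangles. So at every vertex $y$ the first variation gives
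\begin{equation}\label{harm}
\sum_{y'}\log_{Fy}Fy'=0,
\end{equation}
where $y'$ runs over the neighbours of $y$ along short edges.

\emph{Step 1: the vertices $c$.} Let $a_i$ and $b_j$ be the values of $\log_{Fc}F$ at the six neighbours of $c$, and let $\bar a,\bar b$ be their means. By \eqref{harm}, $\bar b=-\bar a$. By Theorem~\ref{comp}, on each triangle at $c$ we have
\begin{equation}\label{hinge}
h^2\ge|a_i-b_j|^2=p^2+q^2-2\langle a_i,b_j\rangle .
\end{equation}
The mean of $-2\langle a_i,b_j\rangle$ over the nine triangles is $2|\bar a|^2\ge0$. Therefore
\begin{equation}\label{lower}
[h^2]\ge[p^2]+[q^2].
\end{equation}

\emph{Step 2: the vertices $v$ and $w$.} At a vertex $v$, the map $\log_{Fv}F$ defines a function $f$ on the points of the configuration and a function $\zeta$ on its lines. By \eqref{harm}, $\zeta$ has mean zero. Let $\mu$ be the mean of $f$. The triangles at $v$ are the incident pairs of a point and a line. On each of them $h=|f|$ and $q\ge|f-\zeta|$. By (C1) and (C3), the mean of $|f-\zeta|^2$ over these triangles is
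\begin{align}
\|f\|^2-\|\bar f\|^2+\|\bar f-\zeta\|^2
&=\|f-\mu\|^2-\|\bar f-\mu\|^2+|\mu|^2+\|\bar f-\mu-\zeta\|^2\notag\\
&\ge\tfrac12\|f\|^2+\tfrac12|\mu|^2+\|\bar f-\mu-\zeta\|^2 .\label{gap}
\end{align}
Thus $[q^2]\ge\frac12[h^2]$. The vertices $w$ give $[p^2]\ge\frac12[h^2]$ in the same way.

Together with \eqref{lower}, this forces equality in every inequality used. Equality in \eqref{hinge} says that the three image vertices of each triangle are collinear or span a flat totally geodesic triangle. At each vertex $v$ or $w$, equality in Step~2 gives $\mu=0$, $\zeta=\bar f$, and equality in (C3). So both $f$ and $\zeta$ are odd.

\emph{Step 3: some triangle is nondegenerate.} Otherwise $F$ extends equivariantly over $\tilde Y$ so that each triangle goes into a geodesic segment. The induced map $Y_0\to M'$ takes values in a finite union of geodesic segments, which is a finite graph. Then the embedding of $G_0$ factors through a free group, contrary to Lemma~\ref{group}.

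\emph{Step 4: the geodesic.} Let $\tau_0$ be a triangle with nondegenerate image, and let its long edge run from $y_0$ to $y_1$. The change of sign is an involution of the link of $y_1$. It takes $\tau_0$ to a triangle $\tau_1$ with long edge from $y_1$ to a vertex $y_2$. Continuing in both directions gives triangles $\tau_k$, $k\in\ZZ$, with long edges $y_ky_{k+1}$ and third vertices $c_k$. The passage from one triangle to the next is a permutation of the triangles with oriented long edge, and it commutes with $G_0$. So the sequence is periodic modulo $G_0$.

Since $f$ and $\zeta$ are odd,
\[
\log_{Fy_k}Fy_{k+1}=-\log_{Fy_k}Fy_{k-1},\qquad\log_{Fy_k}Fc_k=-\log_{Fy_k}Fc_{k-1}.
\]
Hence the points $Fy_k$ lie in order on one geodesic $\gamma$, which projects to a closed geodesic of $M'$. Also every $\tau_k$ has nondegenerate image, so it spans a flat totally geodesic triangle.

Let $Z_k$ be the parallel field along the $k$-th segment of $\gamma$ given by the altitude of this flat triangle. At either end of the segment it is the component of $\log Fc_k$ orthogonal to $\gamma$. So the fields $(-1)^kZ_k$ fit together to a nonzero parallel field $Z\perp\dot\gamma$ along all of $\gamma$. The plane spanned by $Z$ and $\dot\gamma$ has zero curvature. Since $R(\cdot,\dot\gamma)\dot\gamma$ is semidefinite, $R(Z,\dot\gamma)\dot\gamma=0$. Thus $Z$ is a parallel Jacobi field.
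\end{proof}

\section{Thickening the Complex}\label{s:thick}

It remains to show that $G$ does occur in nonpositive curvature. The main step is the following.

\begin{prop}\label{thick}
There are a compact connected Riemannian manifold $(\bar N,g)$ with nonempty boundary, locally isometric to $X_0$, a compact domain $\Omega$ with smooth boundary in its interior $N$, and a metric $g'$ on $N$, such that:
\begin{enumerate}
\item $G$ embeds in $\pi_1(N)$.
\item There is no totally geodesic isometric immersion $\RR^2\to(\bar N,g)$.
\item $g'=g$ on $\Omega$, and $g'$ has negative curvature outside $\Omega$.
\item Near the boundary $g'=\rho^{-2}g$, where $\rho$ is a boundary defining function.
\end{enumerate}
\end{prop}

\subsection{Idea}

We take a neighbourhood of $\Phi(\tilde Y_R)$ whose radius $r$ is large, but small compared with $R$, and we keep distant sheets apart. This neighbourhood is not convex. We describe it by an average $\psi$ of functions of distance. The Hessian of $\psi$ is an average of Hessians of distance functions, up to an error $O(1/r)$. In rank two, this average has a definite positive trace on every flat plane tangent to a level set. That is enough for a conformal change to make all curvatures negative.

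\subsection{Choice of Constants}

\begin{enumerate}
\item Decrease $\epsilon_0$ so that every nontrivial element of $G$ moves every point of $\tilde Y$ by more than $\epsilon_0$.
\item Put $r=\epsilon_0R/(20\Lambda)$. The number $R$ will be chosen large at the end. All other constants are independent of $R$.
\item Fix a smooth nonincreasing function $\chi$ on $[0,\infty)$ with $\chi=1$ on $[0,\frac14]$, $\chi(s)=e^{-2/(1-s)}$ on $[\frac12,1)$ and $\chi=0$ on $[1,\infty)$. Then
\begin{equation}\label{chi}
2\chi(s)+s\chi'(s)\le-\chi(s)\qquad\text{for }s\ge\tfrac12 .
\end{equation}
\item Fix a smooth nondecreasing function $\vartheta\ge0$ which vanishes exactly on $(-\infty,-1]$ and equals $1$ near $0$. Define $\phi$ on $(-\infty,0)$ by $\phi(-1)=0$ and $\phi'(t)=\vartheta(t)/|t|$. Then $\phi''\ge\phi'>0$ on $(-1,0)$, and $\phi(t)+\log|t|$ is constant near $0$.
\end{enumerate}

\subsection{Construction}

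For each $y\in\tilde Y_R$ take a copy $B_y$ of the open ball of radius $2r$ about $\Phi y$ in $X_0$. Identify a point of $B_y$ with the same point of $B_{y'}$ whenever $d(y,y')\le10\Lambda r$. If such a point exists, then $d(y,y')<4\Lambda r$ by (D2). So the identification is transitive.

The quotient $\tilde N_0$ is a manifold with a local isometry to $X_0$. It is Hausdorff, because two different points with the same image in $X_0$ lie in disjoint charts. The group $G$ acts on it by isometries, freely and properly discontinuously by the choice of $\epsilon_0$. Put $N_0=\tilde N_0/G$ and call its metric $g$.

Sending $y$ to the centre of $B_y$ defines a continuous equivariant map $\tilde Y_R\to\tilde N_0$. So $\tilde N_0$ is connected, and the covering $\tilde N_0\to N_0$ gives a left inverse to the induced homomorphism $G\to\pi_1(N_0)$.

Let $d_y$ be the distance from the centre in $B_y$. The function $\chi(d_y/r)$ extends by zero to a smooth function on $\tilde N_0$. Integrating with respect to area, we get a smooth invariant function
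\[
\Theta=r^{-2}\int_{\tilde Y_R}\chi(d_y/r)\,dy .
\]
At a point $\xi$ only the set $Y_\xi=\{y:\xi\in B_y\}$ contributes. It has diameter at most $4\Lambda r$ and area $O(r^2)$. On $N_0$ the function $\Theta$ has compact support.

\begin{lemm}\label{grad}
There are $a,\delta>0$, independent of $R$, such that $\Theta\ge3a$ on the image of $Y$, and $|\nabla\Theta|\ge\delta/r$ wherever $a\le\Theta\le2a$.
\end{lemm}

\begin{proof}
Suppose that $d_y(\xi)<r/2$ for some $y\in Y_\xi$. Then every $y'$ within $r/4$ of $y$ lies in $Y_\xi$ and has $d_{y'}(\xi)<3r/4$. These $y'$ fill an area at least a constant times $r^2$. So $\Theta(\xi)\ge3a$ for a suitable constant $a>0$.

Now let $a\le\Theta(\xi)\le2a$. Then $s_y:=d_y(\xi)/r\ge\frac12$ for all $y\in Y_\xi$. Let $x$ be the image of $\xi$ in $X_0$. By Lemma~\ref{centre} there is a point $y_*$ which lies in all triangles meeting $Y_\xi$ and satisfies $d(x,\Phi y_*)\le C_1r$, with a constant $C_1$.

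For $t\le1$ close to $1$, let $x_t$ be the point on the segment from $\Phi y_*$ to $x$ at the fraction $t$ of its length, and let $\xi_t$ be its lift near $\xi$. For $y\in Y_\xi$ define $y_t$ in the same way on the segment from $y_*$ to $y$. This segment lies in a triangle, so $\Phi$ maps it to a geodesic. By convexity of the distance in $X_0$,
\[
d(x_t,\Phi y_t)\le t\,d(x,\Phi y).
\]
In particular $y_t\in Y_{\xi_t}$ if $s_y<1$ and $t$ is close to $1$. On each triangle $y\mapsto y_t$ is a homothety of ratio $t$ into the same triangle. Therefore
\[
\Theta(\xi_t)\ge t^2r^{-2}\int_{\{y\in Y_\xi:\ s_y<1\}}\chi(ts_y)\,dy,
\]
with equality at $t=1$. Differentiating from the left and using \eqref{chi}, we get
\[
\frac d{dt}\Big|_{t=1}\Theta(\xi_t)\le r^{-2}\int\big(2\chi(s_y)+s_y\chi'(s_y)\big)\,dy\le-\Theta(\xi)\le-a .
\]
The curve $\xi_t$ has speed at most $C_1r$, so $\delta=a/C_1$ will do.
\end{proof}

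Assume $ar\ge1$ and put $\psi=r(a-\Theta)$. Then $\psi<-1$ on the image of $Y$, and $|\nabla\psi|\ge\delta$ wherever $-1\le\psi\le0$. Let $\bar N$ be the component of $\{\psi\le0\}\subset N_0$ which contains the image of $Y$. It is a compact manifold with boundary $\{\psi=0\}\cap\bar N$. Put
\[
\Omega=\{\psi\le-1\}\cap\bar N,\qquad g'=e^{2\phi(\psi)}g .
\]

\subsection{Properties of the Construction}

For a plane $\sigma$ and a vector $b$, write $b^\sigma$ and $b^\perp$ for the components of $b$ tangent and normal to $\sigma$. The next lemma is where we use that $X_0$ has no flats of dimension three.

\begin{lemm}\label{ranktwo}
If $R$ is large, then at every point with $-1\le\psi\le0$ and for every tangent plane $\sigma$,
\[
E(\sigma):=\tr_\sigma\Hess\psi+|(\nabla\psi)^\sigma|^2+2\sqrt{-K(\sigma)}\,|(\nabla\psi)^\perp|>0 .
\]
\end{lemm}

\begin{proof}
Identify the tangent space with $\fp$ by an isometry of $X_0$. Put $k(e,v)=-\langle R(e,v)v,e\rangle\ge0$. This vanishes exactly when $e$ and $v$ commute. With $v=\nabla d_y$, the Hessian of $d_y$ has the eigenvalue $\lambda\coth(\lambda d_y)\ge\lambda$ where $k(\cdot,v)$ has the eigenvalue $\lambda^2>0$, and it is nonnegative on the kernel of $k(\cdot,v)$. Hence $\Hess d_y(e,e)\ge c_0\,k(e,v)$ for a constant $c_0>0$.

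Let $\mu$ be the measure on the unit sphere of $\fp$ obtained by pushing $-r^{-2}\chi'(d_y/r)\,dy$ forward under $y\mapsto\nabla d_y$. Its mass is at most a constant $C_2$. Differentiating $\psi$ gives
\[
\nabla\psi=b:=\int v\,d\mu(v),\qquad\Hess\psi(e,e)\ge c_0\int k(e,v)\,d\mu(v)-\frac{C_3}r|e|^2 ,
\]
where the last term comes from $\chi''$. So for an orthonormal basis $e_1,e_2$ of $\sigma$ we have $E(\sigma)\ge E_0-2C_3/r$, with
\[
E_0=c_0\int\big(k(e_1,v)+k(e_2,v)\big)\,d\mu(v)+|b^\sigma|^2+2\sqrt{k(e_1,e_2)}\,|b^\perp| .
\]

The function $E_0$ is continuous on the compact set of pairs $(\mu,\sigma)$ for which $\mu$ has mass at most $C_2$ and $|b|\ge\delta$. Suppose it vanishes somewhere. Then $b^\sigma=0$, so $b^\perp\ne0$, and therefore $e_1$ and $e_2$ commute. Every $v$ in the support of $\mu$ commutes with both. Since the rank is two, $v\in\sigma$. But then $b=b^\sigma=0$, a contradiction. So $E_0$ has a positive lower bound independent of $R$.
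\end{proof}

\begin{proof}[Proof of Proposition~\ref{thick}]
Fix $R$ as in Lemma~\ref{ranktwo}.

1. The injection $G\to\pi_1(N_0)$ factors through $\pi_1(N)$.

2. Such an immersion lifts to a map $J:\RR^2\to\tilde N_0$ whose projection to $X_0$ is an isometric embedding. Since $\Theta>0$ on $\bar N$, for each $z$ there is $y(z)$ with $J(z)\in B_{y(z)}$ and $d_{y(z)}(J(z))<r$. If $|z-z'|<r$, then $J(z')\in B_{y(z)}$, so $d(y(z),y(z'))<4\Lambda r$. For all $z,z'$ we have $d(y(z),y(z'))\ge|z-z'|-2r$ by (D1). Thus $z\mapsto y(z)$ is a quasi-isometric embedding of $\RR^2$ in a Gromov hyperbolic space, which is impossible. It follows that $\partial\bar N\ne\emptyset$, since a closed manifold locally isometric to $X_0$ contains immersed flat planes.

3. On $\Omega$ we have $\phi(\psi)=0$. Where $-1<\psi<0$, the formula for a conformal change gives
\[
e^{2\phi}K_{g'}(\sigma)=K(\sigma)-\phi'\tr_\sigma\Hess\psi-\phi''|(\nabla\psi)^\sigma|^2-\phi'^2|(\nabla\psi)^\perp|^2 .
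\]
We have $\phi''\ge\phi'>0$ and $-K+\phi'^2|(\nabla\psi)^\perp|^2\ge2\phi'\sqrt{-K}\,|(\nabla\psi)^\perp|$. So the right hand side is at most $-\phi'E(\sigma)<0$.

4. Take for $\rho$ a suitable constant multiple of $-\psi$.
\end{proof}

\section{From Open to Closed Manifolds}\label{s:close}

A metric $g$ on the interior $N$ of a compact manifold $\bar N$ with boundary $B$ is \emph{conformally compact} if $\rho^2g$ extends to a smooth metric on $\bar N$ for some boundary defining function $\rho$. Such a metric is complete. It has a \emph{funnel} if, for some collar coordinate $x=e^{-t}$ and some metric $h$ on $B$, near $B$ it equals
\[
x^{-2}(dx^2+h)=dt^2+e^{2t}h .
\]

\begin{lemm}\label{funnel}
A conformally compact metric can be changed in an arbitrarily small collar of $B$ so that it has a funnel and has negative curvature in that collar.
\end{lemm}

\begin{proof}
In normal coordinates at the boundary write $\rho^2g=dx^2+h_x$ and $\rho=xe^{u}$, with $u$ smooth. Let $\zeta_0$ be a smooth cutoff function which is $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. Put $\zeta(x)=\zeta_0(\epsilon\log(1/x))$ and replace $g$ by
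\[
x^{-2}e^{-2\zeta u}\big(dx^2+h_0+\zeta\,(h_x-h_0)\big).
\]
This metric has a funnel, and it equals $g$ for $x\ge e^{-1/\epsilon}$.

Consider a point $(x_0,b_0)$ with $x_0\le e^{-1/\epsilon}$. In one of finitely many charts of $B$, substitute $x=x_0x'$ and $b=b_0+x_0b'$. On the set $|x'-1|\le\frac12$, $|b'|\le1$ the new metric differs by $O(\epsilon)$ in the $C^2$ norm from $(cx')^{-2}(dx'^2+h_0(b_0))$, where $c$ is the value of $e^{\zeta u}$ at $(x_0,b_0)$. The latter metric has curvature $-c^2$, and $c$ stays in a compact subset of $(0,\infty)$. So the curvature is negative when $\epsilon$ is small.
\end{proof}

\begin{lemm}\label{warp}
Let $(N,g)$ have a funnel and $K\le0$. Then $ds^2+\cosh^2\!s\;g$ is a conformally compact metric on $\RR\times N$ with $K\le0$. The slice $\{0\}\times N$ is totally geodesic, and all planes of zero curvature are tangent to it. The boundary of the compactification is the double of $\bar N$.
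\end{lemm}

\begin{proof}
The slice is the fixed set of a reflection. A plane has an orthonormal basis $(\cos\alpha\,\partial_s+\sin\alpha\,e_1,\ e_2)$ with $e_1,e_2$ orthonormal and tangent to $N$. Its curvature is
\[
-\cos^2\alpha+\sin^2\alpha\;\frac{K_g(e_1,e_2)-\sinh^2s}{\cosh^2s},
\]
which proves the statements on curvature.

Extend $x$ from the funnel to a positive smooth function on $N$. Put $\tan\theta=\sinh s$ with $|\theta|<\pi/2$, and $\rho=x\cos\theta$. Then $\rho^2$ times the metric is $x^2d\theta^2+x^2g$, which extends smoothly to $\theta=\pm\pi/2$. Over the funnel it equals $x^2d\theta^2+dx^2+h$. This is the product of $B$ with a flat half disc, on which $\rho$ is the distance from the diameter. So it also extends smoothly to $x=0$. The added boundary consists of two copies of $\bar N$ joined along $B$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Start with $(N,g')$ from Proposition~\ref{thick}, and give it a funnel by Lemma~\ref{funnel}. Then apply Lemma~\ref{warp}, followed by Lemma~\ref{funnel}, a total of $n-d\ge2$ times. Keep all collars away from $\Omega$. The result is a manifold $N_n$ of dimension $n$ with a funnel and with $K\le0$. It is homotopy equivalent to $N$, and all its planes of zero curvature are tangent to the totally geodesic submanifold $\Omega$.

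After the first application the boundary is a double of a connected manifold. So it is connected, and its fundamental group maps onto $\pi_1(N)$. By van Kampen's theorem, after each further application this map is an isomorphism. Thus the boundary $B$ of $\bar N_n$ satisfies $\pi_1(B)\cong\pi_1(N_n)$.

For large $T$ let $N_n(T)$ be the compact manifold obtained by removing the part $t>T$ of the funnel. It has $K\le0$ and convex boundary, so it is locally CAT(0). Hence $\pi_1(B)$ is a torsion free CAT(0) group, and $\operatorname{Wh}(\pi_1B)=0$ by Theorem~\ref{wh}. Also $B$ bounds $\bar N_n$. So Theorem~\ref{cap} provides $T$ and $W$. Attach a copy of $N_n(T)$ to each boundary component of $W$. The collar continues the funnel, and we obtain a closed smooth Riemannian manifold $M$ with $K\le0$.

All planes of zero curvature are tangent to the copies of $\Omega$, which is the first property. A flat plane in the universal covering would therefore project into one copy of $\Omega$. Proposition~\ref{thick} excludes this, and $\pi_1(M)$ is hyperbolic by the flat plane theorem. This is the second property.

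Since $N_n(T)$ is locally convex in $M$, its fundamental group embeds in $\pi_1(M)$, and so does $G$. A subgroup of finite index in $\pi_1(M)$ meets $G$ in a subgroup of finite index. The third property follows from Proposition~\ref{force}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
Every nonpositively curved metric on $M'$ has a vector of higher rank. So it is not negatively curved, and by \cite{Eb73} its geodesic flow is not Anosov. If the metric were real analytic, the exponential map of the tangent plane of a flat totally geodesic triangle would be a flat plane, by analytic continuation. This is impossible because $\pi_1(M')$ is hyperbolic.
\end{proof}

\begin{rema}
The number $d=8m$ comes from a probabilistic argument and is very large. We do not know the least dimension in which such manifolds exist. Nor does the argument decide whether $M$ has an Anosov metric with some positive curvature.
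\end{rema}

\begin{thebibliography}{MSY}
\bibitem[Bel]{Bel} I.~Belegradek, An assortment of negatively curved ends, J. Topol. Anal. 5 (2013); arXiv:1212.3828.
\bibitem[BH]{BH} M.~Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.
\bibitem[BL]{BL} A.~Bartels and W.~L\"uck, The Borel conjecture for hyperbolic and CAT(0)-groups, Ann. of Math. 175 (2012).
\bibitem[BS]{BS} S.~Buyalo and V.~Schroeder, Invariant subsets of rank 1 manifolds, Manuscripta Math. 107 (2002).
\bibitem[DJL]{DJL} M.~Davis, T.~Januszkiewicz and J.-F.~Lafont, 4-dimensional locally CAT(0)-manifolds with no Riemannian smoothings, Duke Math. J. 161 (2012).
\bibitem[Eb72]{Eb72} P.~Eberlein, Geodesic flow in certain manifolds without conjugate points, Trans. Amer. Math. Soc. 167 (1972).
\bibitem[Eb73]{Eb73} P.~Eberlein, When is a geodesic flow of Anosov type? I, J. Differential Geom. 8 (1973).
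\bibitem[EO]{EO} P.~Eberlein and B.~O'Neill, Visibility manifolds, Pacific J. Math. 46 (1973).
\bibitem[Gar]{Gar} H.~Garland, $p$-adic curvature and the cohomology of discrete subgroups of $p$-adic groups, Ann. of Math. 97 (1973).
\bibitem[Gro]{Gro} M.~Gromov, Sign and geometric meaning of curvature, Rend. Sem. Mat. Fis. Milano 61 (1991).
\bibitem[IN]{IN} H.~Izeki and S.~Nayatani, Combinatorial harmonic maps and discrete-group actions on Hadamard spaces, Geom. Dedicata 114 (2005).
\bibitem[MSY]{MSY} N.~Mok, Y.-T.~Siu and S.-K.~Yeung, Geometric superrigidity, Invent. Math. 113 (1993).
\bibitem[Ont]{Ont} P.~Ontaneda, Riemannian hyperbolization, Publ. Math. IH\'ES 131 (2020); arXiv:1406.1730.
\bibitem[Rei]{Rei} B.~Reinold, \emph{Vectors of higher rank on a Hadamard manifold with compact quotient}, Dissertation, Universit\"at Z\"urich, 2003; arXiv:math/0311025.
\bibitem[Tro]{Tro} J.~Tropp, User-friendly tail bounds for sums of random matrices, Found. Comput. Math. 12 (2012).
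\bibitem[Wan]{Wan} M.-T.~Wang, A fixed point theorem of discrete group actions on Riemannian manifolds, J. Differential Geom. 50 (1998).
\bibitem[WZ]{WZ} W.~Wang and J.~Zhu, The metric extension problem under positive and negative curvature conditions, arXiv:2609.21518.
\bibitem[Zuk]{Zuk} A.~\.Zuk, La propri\'et\'e (T) de Kazhdan pour les groupes agissant sur les poly\`edres, C. R. Acad. Sci. Paris 323 (1996).
\end{thebibliography}

\end{document}
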